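\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathscr B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sharp maximal regularity with Neumann conditions]{Sharp maximal regularity for viscous
Hamilton--Jacobi equations with Neumann conditions on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

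\begin{document}

\begin{abstract}
We consider the equation $-\Delta u+|\nabla u|^\gamma=f$, $\gamma>1$, with Neumann conditions on a
smooth relatively compact domain of a $d$-dimensional Riemannian manifold. No convexity is assumed.
For $1<q\le p$ we prove the linear estimate
$\|D^2u\|_{L^q}+\||\nabla u|^\gamma\|_{L^q}\le C(\|f^+\|_{L^q}+\|f^-\|_{L^p})$ whenever
$q>\frac{d-1}{\gamma\gamma'}$, $p\ge\frac d{\gamma'}$ and $q,p$ are not both equal to
$\frac d{\gamma'}$. For all other pairs we show that no a priori bound holds, already on Euclidean
domains. Thus the classical threshold $d/\gamma'$ concerns only the negative part of the source,
while the positive part has a lower threshold of its own. At $q=p=d/\gamma'$ we obtain a weak-type
estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a priori estimates in Sobolev spaces for the Neumann problem
\begin{equation}\label{hj}
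\begin{cases}
-\Delta u+|\nabla u|^\gamma=f&\text{in }\Omega\subset M,\\
\partial_\nu u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $(M^d,g)$ is a Riemannian manifold, $\Omega$ is a smooth domain with compact closure and
$\gamma>1$. Such problems come from the ergodic control of reflected diffusions and from stationary
Mean Field Games. P.-L.~Lions asked for which $q$ they enjoy \emph{maximal $L^q$-regularity}, meaning
that a bound for $f$ in $L^q$ gives a bound in $L^q$ for each of the two terms on the left. Writing
$\gamma'=\frac\gamma{\gamma-1}$, we shall meet the two exponents
\[
q_c:=\frac d{\gamma'},\qquad q_*:=\frac{d-1}{\gamma\gamma'} .
\]
The first is dictated by scaling. The second appears to be new in this context.

Cirant and Goffi \cite{CG} proved maximal regularity on the flat torus for $q>\max\{q_c,2\}$, and
showed that it fails for $q\le q_c$. Goffi and Pediconi \cite[Theorem 3.2]{GP} proved it for
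\eqref{hj} in the same range, provided that the second fundamental form of $\partial\Omega$ is
non-negative, and asked whether convexity can be dispensed with. Both papers use the integral
Bernstein method, as does the quasilinear extension on convex domains in \cite{CGL}. Interior estimates
for $q>q_c$ were obtained by blow-up in \cite{CV,CKWZ}, and the subquadratic Dirichlet problem was
treated by duality in \cite{Go1}. At $q=q_c$, bounds are known for equi-integrable families of sources,
see \cite{Go1,CGL} and the recent paper of Kong \cite{Ko}. In most of these results the bound depends on
$\|f\|_{L^q}$ in an uncontrolled way. A bound that is linear in $f$ is proved for $d=\gamma=q=2$ in
\cite{Go2}, following an idea of Lions. That paper discusses the few other quantitative results, such
as those of \cite{CGL} for $q\ge d$, and lists a quantitative estimate in the general case as an open
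problem. To our knowledge, no earlier result gives maximal regularity for $1<q<q_c$ under a sign
condition on $f$.

\smallskip
Our first result, Theorem \ref{main1}, is the estimate
\begin{equation}\label{est}
\|D^2u\|_{L^q(\Omega)}+\||\nabla u|^\gamma\|_{L^q(\Omega)}
\le C\big(\|f^+\|_{L^q(\Omega)}+\|f^-\|_{L^p(\Omega)}\big)
\end{equation}
for $1<q\le p$ such that
\begin{equation}\label{A}\tag{A}
q>q_*,\qquad p\ge q_c,\qquad (q,p)\ne(q_c,q_c).
\end{equation}
Taking $p=q$, we get maximal regularity for every $q>\max\{1,q_c\}$, on every smooth domain, with a
bound that is linear in $f$ and hence uniform in the viscosity. Taking $p=\infty$, we see that for
sources bounded from below, as in Mean Field Games with increasing coupling, maximal regularity
persists down to $\max\{1,q_*\}$. Since $q_*\le\frac{d-1}4$, it then holds for all $q>1$ when $d\le5$.
For $\gamma=2$ the threshold drops from $\frac d2$ to $\frac{d-1}4$. Theorem \ref{main2} treats the
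corner $q=p=q_c$, where we prove a weak-type estimate with no equi-integrability assumption.

Our last result, Theorem \ref{main3}, says that \eqref{A} cannot be improved. When it fails, the left
side of \eqref{est} is not bounded by any non-decreasing function of the right side.

\smallskip
The origin of $q_*$ can be explained informally as follows. The known obstruction to maximal regularity
is a radial solution of the homogeneous equation with a singular minimum. If $f\ge0$, the minimum
principle rules this out, unless the singular point is the head of a descending channel. In a channel
of width $\eta$ the function must descend with slope $\eta^{-1/(\gamma-1)}$. At unit distance its walls
therefore have slope $\eta^{-\gamma'}$, and they contribute $\eta^{d-1-q\gamma\gamma'}$ to
$\int|f|^q$. Thin channels are thus expensive for $q>q_*$ and cheap for $q<q_*$.

The proof of \eqref{est} does not differentiate the equation, so the boundary can be removed by
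reflection. The main step is a pointwise lower bound which excludes thin channels (Lemma \ref{lower}).
It combines an iteration in the style of Domar \cite{Do}, the measure estimate by sliding paraboloids
(see Savin \cite{Sa}), and a selection of good spheres, a device which also replaces $d$ by $d-1$ in the
work of Bella and Sch\"affner \cite{BS}. We then conclude by the approximation method of Caffarelli and
Peral \cite{CP}, in the stopping-time form of Acerbi and Mingione \cite{AM}. The counterexample for
$q\le q_*$ consists of many radial singularities, joined by a tree of channels.

\medskip
\noindent\textit{Plan of the paper.} Section \ref{s2} fixes the geometric setting and gathers some local
estimates. The three theorems are stated and proved in Section \ref{s3}. Section \ref{s4} gives
applications to small viscosity and to equations with an unbounded drift.

\section{Preliminaries}\label{s2}

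We set $\beta:=\gamma'-1=\frac1{\gamma-1}$, and we often use the identities $\beta\gamma=\gamma'$ and
$\gamma+\gamma'=\gamma\gamma'$.

\subsection{The Riemannian setting}\label{geom}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $d\ge2$. Throughout, $\Omega\subset M$ is a
connected open set whose closure is a compact smooth submanifold with boundary. The boundary may be
empty. We write $\nabla$, $D^2$, $\Delta=\Delta_g$ and $\vol$ for the Riemannian gradient, Hessian,
Laplacian and measure. In coordinates, $Du$ is the Euclidean gradient and $B_r(x)$ is a Euclidean ball.

The linear theory of the Neumann problem \cite{ADN} gives, for $1<q<\infty$ and $\partial_\nu u=0$,
\begin{equation}\label{cz}
\|\nabla u\|_{W^{1,q}(\Omega)}\le C\|\Delta u\|_{L^q(\Omega)},\qquad
\|D^2u\|_{L^{q,\infty}(\Omega)}\le C\|\Delta u\|_{L^{q,\infty}(\Omega)} ,
\end{equation}
where the second inequality follows from the first by interpolation.

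Let $\widehat M$ be the double of $\overline\Omega$, or $\Omega$ itself if $\partial\Omega=\emptyset$.
We give it the smooth structure defined by Fermi coordinates $(x',t)$ near $\partial\Omega$. The doubled
metric, still called $g$, has the form $dt^2+g_{|t|}$ there, and so it is Lipschitz. If
$u\in C^2(\overline\Omega)$ solves \eqref{hj}, its even extension belongs to $W^{2,\infty}(\widehat M)$
and solves the equation a.e.\ on the closed manifold $\widehat M$, with $f$ extended evenly. We denote
the open metric balls of $\widehat M$ by $\BB(x,r)$.

A metric on a Euclidean ball is called \emph{$\delta$-flat} if
$\|g_{ij}-\delta_{ij}\|_{W^{1,\infty}}\le\delta$. We fix $\delta_0=\delta_0(d)$ such that, for
$\delta_0$-flat metrics, Riemannian and Euclidean lengths and volumes agree up to a factor $2$.
Composing the charts of a finite atlas with affine maps, we find $r_0,\Lambda>0$ with the following
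property. For $x\in\widehat M$ and $0<R\le r_0$ there is a parametrization
$\chi_{x,R}:B_4\to\widehat M$ such that
\begin{equation}\label{chart}
R^{-2}\chi_{x,R}^*g\ \text{ is $\Lambda R$-flat},\qquad
\BB(x,\tfrac R2)\subset\chi_{x,R}(B_1),\qquad \chi_{x,R}(B_4)\subset\BB(x,8R).
\end{equation}
Moreover, $\vol\BB(x,r)$ is comparable to $r^d$ for $r\le8r_0$. The maximal operator
\[
\MM_sf(x):=\sup_{0<r\le8r_0}\Big(\fint_{\BB(x,r)}|f|^s\Big)^{1/s}
\]
maps $L^s$ to $L^{s,\infty}$, and is bounded on $L^q$ and on $L^{q,\infty}$ for $q>s$.

\subsection{Local estimates}
Put $\WW(B):=\bigcap_{r<\infty}W^{2,r}_{\rm loc}(B)$. Differential inequalities for functions in $\WW$
are understood a.e. Let $g$ be $\delta$-flat with $\delta\le\delta_0$, and let $U\in\WW$ satisfy
$-\Delta_gU+c|\nabla U|^\gamma\ge0$. Since $\nabla U$ is locally bounded, $U$ obeys the minimum
principle \cite[Theorem 9.1]{GT}. By Bony's principle \cite{Bo}, if $\varphi\in C^2$ and $U-\varphi$ has
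a local minimum at $x$, then
\begin{equation}\label{bony}
-g^{ij}\partial_{ij}\varphi+C\delta|D\varphi|+c|\nabla\varphi|^\gamma\ge0\quad\text{at }x .
\end{equation}

\begin{lemma}\label{cacc}
Let $g$ be $\delta_0$-flat, $\kappa>0$ and $h\ge0$. If $U\in\WW(B_{2\rho})$ satisfies
$-\Delta_gU+\frac\kappa2|\nabla U|^\gamma\le\kappa h$, then
\begin{equation}\label{cacc1}
\fint_{B_\rho}|DU|^\gamma\le C\fint_{B_{2\rho}}h+C(\kappa\rho)^{-\gamma'},\qquad
\kappa\int_{B_\rho}|DU|^\gamma\le C\kappa\int_{B_{2\rho}}h+\frac C\rho\int_{B_{2\rho}}|DU| .
\end{equation}
\end{lemma}

\begin{proof}
Test the inequality with $\zeta^{\gamma'}$, where $\zeta$ is a standard cut-off function. This gives
the second bound at once. For the first, use in addition
$\gamma'\zeta^{\gamma'-1}|\nabla\zeta||\nabla U|\le
\frac\kappa4\zeta^{\gamma'}|\nabla U|^\gamma+C\kappa^{-\beta}|\nabla\zeta|^{\gamma'}$.
\end{proof}

We shall need the following known estimate. \emph{A continuous viscosity solution of the Euclidean
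equation $-\Delta v+|Dv|^\gamma=0$ in $B_2$ is Lipschitz in $B_1$, with a constant depending only on
$d$ and $\gamma$.} It goes back to Lions \cite{Li} for classical solutions. For viscosity solutions see
\cite[Theorem 3.1]{AT}, and also \cite{CLP}.

\begin{lemma}\label{hom}
Let $\kappa\ge0$, and let $v\in C(B_4)$ be a viscosity solution of $-\Delta v+\kappa|Dv|^\gamma=0$.
Then $v\in\WW(B_4)$ and $\|Dv\|_{L^\infty(B_1)}\le C(d,\gamma)\|v\|_{L^1(B_4)}$.
\end{lemma}

\begin{proof}
We may assume $\kappa>0$. By the estimate just quoted, applied to $\kappa^\beta v$, the function $v$ is
locally Lipschitz and $\kappa^\beta|Dv|\le C$ in $B_3$. Hence $\Delta v$ is locally bounded in the
viscosity sense, and so in the sense of distributions. It follows that $v\in\WW(B_4)$ and that the
equation holds a.e. In $B_3$ we get $|\Delta v|\le C|Dv|$, with $C$ independent of $\kappa$. The claim
follows from the linear estimates \cite[Theorems 9.20 and 9.11]{GT}.
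\end{proof}

The next lemma is a standard small-data existence result, compare \cite{HMV}. We use it to remove $f^-$.

\begin{lemma}\label{corr}
Let $1<s<d$ and $1<p<\infty$ with $p\ge q_c$. There are $\eps_1,C>0$ with the following property. If
$g$ is $\eps_1$-flat on $B_4$, $F\in L^\infty(B_4)$, $\mu>0$ and $\mu^\beta\|F\|_{L^p}\le\eps_1$, then
some $w\in\WW(B_4)$ satisfies
\[
-\Delta_gw=F+\mu|\nabla w|^\gamma,\qquad
\|w\|_{W^{2,s}(B_4)}+\mu\||\nabla w|^\gamma\|_{L^s(B_4)}\le C\|F\|_{L^s(B_4)} .
\]
\end{lemma}

\begin{proof}
Replacing $w$ by $\mu^\beta w$, we may take $\mu=1$. Fix $r\in(\max\{1,q_c\},d)$. For small $\eps_1$,
the solution operator of the Dirichlet problem for $-\Delta_g$ maps $L^m$ to $W^{2,m}$ for $m=p,s,r$,
with norm at most some $A$ independent of $g$. Let
\[
\mathcal K:=\{w\in W^{1,r}_0(B_4):\ \|w\|_{W^{2,m}}\le2A\|F\|_{L^m}\ \text{for }m=p,s,r\}.
\]
As $p\ge q_c$, we have $W^{2,p}\subset W^{1,p\gamma}$ and $d(\gamma-1)\le p\gamma$. Thus, for
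$w\in\mathcal K$, we get $\||\nabla w|^\gamma\|_{L^p}\le C\eps_1^{\gamma-1}\|F\|_{L^p}$ and
\[
\||\nabla w|^\gamma\|_{L^m}\le\||\nabla w|^{\gamma-1}\|_{L^d}\|\nabla w\|_{L^{md/(d-m)}}
\le C\eps_1^{\gamma-1}\|F\|_{L^m},\qquad m=s,r .
\]
For small $\eps_1$, the map $w\mapsto(-\Delta_g)^{-1}(F+|\nabla w|^\gamma)$ therefore preserves
$\mathcal K$. Since $r>q_c$, the convex set $\mathcal K$ is compact in $W^{1,r\gamma}$, and the map is
continuous in this topology. Schauder's theorem gives a fixed point $w$. If $w\in W^{2,m}$ with
$r\le m<d$, the equation gives $w\in W^{2,m_1}$, where
$\frac1{q_c}-\frac1{m_1}=\gamma(\frac1{q_c}-\frac1m)$. After finitely many steps the exponent reaches
$d$, and then $w\in\WW$.
\end{proof}

\section{Main results}\label{s3}

Let $\Omega$ be as in Section \ref{geom} and let $\gamma>1$. The constants in the first two theorems
depend only on $(\overline\Omega,g)$, $\gamma$ and the exponents.

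\begin{theorem}\label{main1}
Let $1<q<\infty$ and $q\le p\le\infty$ satisfy \eqref{A}. Then there is $C>0$ such that every solution
$u\in C^2(\overline\Omega)$ of \eqref{hj} satisfies
\[
\|D^2u\|_{L^q(\Omega)}+\||\nabla u|^\gamma\|_{L^q(\Omega)}
\le C\big(\|f^+\|_{L^q(\Omega)}+\|f^-\|_{L^p(\Omega)}\big).
\]
\end{theorem}

The normalization $\frac1\gamma|\nabla u|^\gamma$ of \cite{GP} is reduced to ours by multiplying $u$ by
a constant. At the excluded corner we have the following substitute.

\begin{theorem}\label{main2}
Assume $q_c>1$. There are $\eps_*,C>0$ such that, for every solution $u\in C^2(\overline\Omega)$ of
\eqref{hj}:
\begin{enumerate}
\item[(i)] $\|D^2u\|_{L^{q_c,\infty}(\Omega)}+\||\nabla u|^\gamma\|_{L^{q_c,\infty}(\Omega)}
\le C\|f\|_{L^{q_c}(\Omega)}$;
\item[(ii)] if $K\ge0$ and $\|(f^--K)^+\|_{L^{q_c}(\Omega)}\le\eps_*$, then
\[
\|D^2u\|_{L^{q_c}(\Omega)}+\||\nabla u|^\gamma\|_{L^{q_c}(\Omega)}\le C\big(\|f\|_{L^{q_c}(\Omega)}+K\big).
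\]
\end{enumerate}
\end{theorem}

With $K=0$, part (ii) is the small-data statement asked for in \cite[Section 3.3]{GP}. It also applies,
with a common $K$, to any family of sources whose negative parts are equi-integrable in $L^{q_c}$.
Finally, Theorem \ref{main1} is optimal.

\begin{theorem}\label{main3}
Let $\Omega$ be a bounded smooth domain of $\R^d$ or a flat torus. Let $1<q<\infty$ and
$q\le p\le\infty$ violate \eqref{A}. Then there are solutions $u_k\in C^2(\overline\Omega)$ of
\eqref{hj}, with sources $f_k$, such that
\[
\sup_k\big(\|f_k^+\|_{L^q(\Omega)}+\|f_k^-\|_{L^p(\Omega)}\big)<\infty,\qquad
\||\nabla u_k|^\gamma\|_{L^q(\Omega)}\to\infty .
\]
If $q\le q_*$, one can even have $\|f_k^+\|_{L^q(\Omega)}+\|f_k^-\|_{L^\infty(\Omega)}\to0$.
\end{theorem}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Both theorems follow from Proposition \ref{master} below. We deduce them from it in Part I, and we prove
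the proposition in Part II.

\subsubsection{Part I}
We work on $\widehat M$. Given $p$ and $\eps_0>0$, we measure the concentration of $f^-$ by the lower
semicontinuous function
\[
\NN(x):=\sup\Big\{r^{-\gamma'}:\ 0<r\le8r_0,\ \ r^{\gamma'-\frac dp}\|f^-\|_{L^p(\BB(x,r))}>\eps_0\Big\},
\]
with $\sup\emptyset:=0$. Directly from the definition,
\begin{equation}\label{NM}
\NN\le C\eps_0^{-1}\MM_p(f^-).
\end{equation}

\begin{prop}\label{master}
Let $\max\{1,q_*\}<q<\infty$, and let $1<p<\infty$ with $p\ge q_c$. There are $\eps_0,C>0$ such that
every solution $u\in C^2(\overline\Omega)$ of \eqref{hj} satisfies
\[
\||\nabla u|^\gamma\|_X\le C\big(\|f\|_X+\|\NN\|_X\big)
\qquad\text{for }X=L^q(\widehat M)\text{ and }X=L^{q,\infty}(\widehat M).
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By the equation and \eqref{cz}, it is enough to bound $|\nabla u|^\gamma$.

Assume \eqref{A}. If $q<p$, apply Proposition \ref{master} with a finite exponent $\tilde p\in(q,p]$,
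$\tilde p\ge q_c$, in place of $p$. By \eqref{NM},
\[
\|\NN\|_{L^q}\le C\|\MM_{\tilde p}(f^-)\|_{L^{\tilde p,\infty}}\le C\|f^-\|_{L^p}.
\]
If $q=p$, then $q>q_c$. We take $\tilde p\in(\max\{1,q_c\},q)$ and use that $\MM_{\tilde p}$ is bounded
on $L^q$. This proves Theorem \ref{main1}.

For Theorem \ref{main2} we take $q=p=q_c$, which is allowed because $q_c>q_*$. Part (i) follows from
\eqref{NM} with $X=L^{q_c,\infty}$. For (ii), let $\eps_*:=\eps_0/4$. Then
$\|f^-\|_{L^{q_c}(\BB(x,r))}\le\frac{\eps_0}2+CKr^{\gamma'}$, and this exceeds $\eps_0$ only if
$r^{-\gamma'}\le2CK/\eps_0$. Hence $\NN\le2CK/\eps_0$.
\end{proof}

\subsubsection{Part II}
We begin with the lemma that produces the exponent $q_*$. It is important that its constant does not
depend on $\kappa$.

\begin{lemma}\label{lower}
Let $s>\max\{1,q_*\}$ and $\kappa>0$, and let $g$ be $\delta_0$-flat on $B_4$. Let $U\in\WW(B_4)$ and
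$h\ge0$ satisfy
\begin{equation}\label{two}
-\Delta_gU+2\kappa|\nabla U|^\gamma\ge0,\qquad-\Delta_gU+\tfrac\kappa2|\nabla U|^\gamma\le\kappa h .
\end{equation}
If $\|U\|_{L^1(B_4)}\le1$ and $(1+\kappa)^{\gamma'}\|h\|_{L^s(B_4)}\le1$, then $U\ge-C(d,\gamma,s)$ in
$B_1$.
\end{lemma}

\begin{proof}
The condition $s>q_*$ means that $\frac{d-1}{s\gamma}<1+\beta$. We can thus fix $a>0$ and $\eps>0$ with
\[
\frac{d-1}{s\gamma}\le1+a,\qquad(1+\eps)a<\beta,\qquad\eps<\frac1{2d}.
\]

\emph{Step 1: good spheres.} Let $\varphi(t):=\int_{\partial B_t}h^s$ for $0<t<4$, and $\varphi:=0$
elsewhere. By the one-dimensional maximal inequality, there is an absolute constant $A$ such that the
closed set
\[
\mathcal G:=\Big\{t\in[1,2]:\ \int_{t-\rho}^{t+\rho}\varphi\le A\rho\|h\|_{L^s}^s\ \text{ for all }\rho>0\Big\}
\]
has measure at least $\frac12$. If $|x|\in\mathcal G$ and $\rho\le\frac12$, then
$\fint_{B_{2\rho}(x)}h\le C\rho^{-(d-1)/s}\|h\|_{L^s}$. Lemma \ref{cacc} then gives
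\begin{equation}\label{goodgrad}
\fint_{B_\rho(x)}|DU|\le C(1+\kappa)^{-\beta}\rho^{-1-a}+C(\kappa\rho)^{-\beta}.
\end{equation}

\emph{Step 2: a deep point is narrow.} Let $|x|\in\mathcal G$ and $U(x)=-L$, with $L\ge2^{2d}$. Set
\[
G:=L^{1+\eps},\qquad r_1:=L^{-\frac1{2d}},\qquad r:=\min\{r_1,\kappa^{-1}G^{1-\gamma}\}.
\]
We claim that, for some $\sigma=\sigma(d,\gamma,s)>0$,
\begin{equation}\label{narrow}
\fint_{B_r(x)}|U|\le CL^{1-\sigma}.
\end{equation}
We have $\fint_{B_{r_1}(x)}|U|\le CL^{1/2}$, which settles the case $r=r_1$. Otherwise
$r=\kappa^{-1}G^{1-\gamma}$, so that $(\kappa\rho)^{-\beta}\le G$ for $\rho\ge r$. We apply the
Poincar\'e inequality and \eqref{goodgrad} on the balls with radii $2^{-j}r_1\ge r$, and sum. This gives
\[
\fint_{B_r(x)}|U|\le CL^{1/2}+C(1+\kappa)^{-\beta}r^{-a}+CGr_1 .
\]
Here $(1+\kappa)^{-\beta}r^{-a}\le G^{a/\beta}=L^{(1+\eps)a/\beta}$ and $Gr_1=L^{1+\eps-\frac1{2d}}$.
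Both exponents are less than $1$, and \eqref{narrow} follows.

\emph{Step 3: near a deep point there is a deeper one.} We show that if $L\ge L_0(d,\gamma,s)$, then
\begin{equation}\label{deeper}
\min_{\overline{B_r(x)}}U<-L-Gr .
\end{equation}
Suppose not, and set $V(y):=(U(x+ry)+L)/(Gr)$. Then $V(0)=0$ and $V\ge-1$ on $\overline{B_1}$. Since
$\kappa rG^{\gamma-1}\le1$, we have $\Delta V\le2|\nabla V|^\gamma$ with respect to the $\delta_0$-flat
metric $g_{ij}(x+ry)$. For $|\xi|<1$, the function $V(y)+2|y|^2-\xi\cdot y$ vanishes at $0$ and is
positive on $\partial B_1$, so its minimum is attained in $B_1$. Let $\Gamma$ be the set of all these
minimum points, as $\xi$ varies. On $\Gamma$ we have $V\le1$ and $|DV|\le5$. At a.e.\ point of $\Gamma$
the matrix $D^2V+4I$ is non-negative, and its trace is bounded by the differential inequality. The map
$y\mapsto DV(y)+4y$ lies in $W^{1,m}$ for $m>d$, and the image of $\Gamma$ contains $B_1$. By the area
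formula,
\[
|B_1|\le\int_\Gamma\det(D^2V+4I)\le C|\Gamma| .
\]
Thus $U\le-L+Gr\le-L/2$ on a fixed fraction of $B_r(x)$. For large $L$ this contradicts \eqref{narrow}.

\emph{Step 4: iteration.} The function $m(t):=-\min_{\overline{B_t}}U$ is finite and non-decreasing on
$[1,3]$. We may assume $m(1)\ge L_0$. Let $t\in\mathcal G$. By the minimum principle, $U(x)=-m(t)$ for
some $x\in\partial B_t$. With $r=r(t)$ as in Step 2, \eqref{deeper} gives
$m(t+r)\ge m(t)(1+r\,m(t)^\eps)$. As $r\,m(t)^\eps\le1$, we deduce
\[
m(t)^{-\eps}-m(t+r)^{-\eps}\ge c\,r .
\]
Let $t_1:=\min\mathcal G$, and let $t_{k+1}$ be the first point of $\mathcal G$ not smaller than
$t_k+r(t_k)$. Since $m$ is bounded, $r(t)$ is bounded away from zero and the process stops. The
intervals $[t_k,t_k+r(t_k))$ are disjoint and cover $\mathcal G$. Therefore
\[
\tfrac12\le\sum_kr(t_k)\le c^{-1}m(1)^{-\eps},
\]
which is the required bound for $m(1)$.
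\end{proof}

We use this bound to show that, when the source is small, the gradient is bounded off a small set.

\begin{lemma}\label{approx}
Let $\max\{1,q_*\}<s<d$, and let $1<p<\infty$ with $p\ge q_c$. There is $N=N(d,\gamma)\ge1$ such that
for every $\eps>0$ the following holds for some $\delta\in(0,\delta_0]$. Let $g$ be $\delta$-flat on
$B_4$, $\kappa>0$, $f\in L^\infty(B_4)$, and let $u\in\WW(B_4)$ solve
$-\Delta_gu+\kappa|\nabla u|^\gamma=\kappa f$. Assume that
\[
\|Du\|_{L^1(B_4)}\le1,\qquad\|f\|_{L^s(B_4)}\le\delta,
\]
and that either $\kappa\ge1/\delta$ or $\kappa^{\gamma'}\|f^-\|_{L^p(B_4)}\le\delta$. Then
$|\{|Du|>N\}\cap B_1|\le\eps$.
\end{lemma}

\begin{proof}
The value of $N$ is fixed in Step 3. Suppose that $(g_n,\kappa_n,f_n,u_n)$ violate the conclusion for
some $\eps$, with $\delta=\delta_n\to0$ and $\int_{B_4}u_n=0$. If $\kappa_n\to\infty$ along a
subsequence, Lemma \ref{cacc} gives $Du_n\to0$ in $L^\gamma(B_1)$, a contradiction. So we may assume
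that $\kappa_n\to\kappa\in[0,\infty)$, that $\kappa_n^{\gamma'}\|f_n^-\|_{L^p}\le\delta_n$, and that
$u_n\to v$ in $L^1(B_4)$, where $\|v\|_{L^1}\le C(d)$.

\emph{Step 1: removing $f^-$.} For each $\theta>0$ there is $\Lambda_\theta$ such that
$\big||\xi-\xi'|^\gamma-|\xi|^\gamma\big|\le\theta|\xi|^\gamma+\Lambda_\theta|\xi'|^\gamma$ for all
vectors $\xi,\xi'$. Choose $\theta_n\to0$ so slowly that $\Lambda_n:=\Lambda_{\theta_n}$ satisfies
$\Lambda_n^\beta\delta_n\le\eps_1$ for large $n$. Lemma \ref{corr}, with $F=\kappa_nf_n^-$ and
$\mu=\kappa_n\Lambda_n$, gives $w_n$ such that
\[
-\Delta_{g_n}w_n=\kappa_n\big(f_n^-+\Lambda_n|\nabla w_n|^\gamma\big),\qquad
\|w_n\|_{W^{2,s}}+\Lambda_n\||\nabla w_n|^\gamma\|_{L^s}\to0 .
\]
Let $U_n:=u_n+w_n$ and $h_n:=f_n^++2\Lambda_n|\nabla w_n|^\gamma$. Then $U_n\to v$ in $L^1$, $DU_n$ is
bounded in $L^1$, $h_n\to0$ in $L^s$, and
\begin{equation}\label{twon}
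-\Delta_{g_n}U_n+(1+\theta_n)\kappa_n|\nabla U_n|^\gamma\ge0,\qquad
-\Delta_{g_n}U_n+(1-\theta_n)\kappa_n|\nabla U_n|^\gamma\le\kappa_nh_n .
\end{equation}

\emph{Step 2: the limit is continuous.} If $\kappa>0$, then $DU_n$ is bounded in $L^\gamma_{\rm loc}$ by
Lemma \ref{cacc}. By the second inequality in \eqref{twon} and weak lower semicontinuity,
\begin{equation}\label{sub}
-\Delta v+\kappa|Dv|^\gamma\le0\quad\text{in the sense of distributions},
\end{equation}
the gradient term being absent if $\kappa=0$. In particular $v$ is subharmonic, and we take its upper
semicontinuous representative.

Let $B_{4r}(x)\subset B_4$, $c\in\R$ and $\omega>r^{-d}\|v-c\|_{L^1(B_{4r}(x))}$. For large $n$, the
function $(U_n(x+r\,\cdot)-c)/\omega$ has $L^1(B_4)$ norm at most $1$. It satisfies \eqref{two} with the
coefficient $\kappa_n\omega^{\gamma-1}r^{2-\gamma}$, which is bounded, and with the function
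$(r/\omega)^\gamma h_n(x+r\,\cdot)$, which tends to $0$ in $L^s$. Lemma \ref{lower} thus applies for
large $n$, and yields
\begin{equation}\label{liminf}
\liminf_{n\to\infty}\ \inf_{B_r(x)}U_n\ \ge\ c-C\fint_{B_{4r}(x)}|v-c| .
\end{equation}
The same lower bound holds for $v$ a.e.\ in $B_r(x)$, and hence everywhere in $B_r(x)$, because $v$ is
the pointwise limit of its averages. In particular $v$ is finite. Upper semicontinuity and the sub-mean
value property give $\fint_{B_{4r}(x)}|v-v(x)|\to0$ as $r\to0$. Choosing $c=v(x)$, we conclude that $v$
is also lower semicontinuous.

\emph{Step 3: the limit is a solution.} By \eqref{sub} and Jensen's inequality, the mollifications of
$v$ are classical subsolutions of $-\Delta v+\kappa|Dv|^\gamma=0$. They converge locally uniformly, so
$v$ is a viscosity subsolution.

Next, \eqref{liminf} and the continuity of $v$ give $\liminf_n\inf_E(U_n-v)\ge0$ for compact
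$E\subset B_4$. By the $L^1$ convergence, every $x$ is a limit of points $y_n$ with $U_n(y_n)\to v(x)$.
Hence, if $\varphi\in C^2$ and $v-\varphi$ has a strict local minimum at $x$, then $U_n-\varphi$ has
local minima at points $x_n\to x$. From \eqref{twon} and \eqref{bony} we obtain
$-\Delta\varphi(x)+\kappa|D\varphi(x)|^\gamma\ge0$. So $v$ is a viscosity solution. By Lemma \ref{hom},
$v\in\WW(B_4)$ and $|Dv|\le N-1$ in $B_1$, where $N$ depends only on $d$ and $\gamma$.

\emph{Step 4: convergence of the gradients.} We use a truncation argument as in \cite{BM}. Let
$z_n:=u_n-v$. By the second bound in \eqref{cacc1}, both $\Delta_{g_n}z_n$ and $Dz_n$ are bounded in
$L^1(B_2)$. Multiply $\Delta_{g_n}z_n$ by $\zeta\max\{-k,\min\{z_n,k\}\}$, where $k>0$ and
$\zeta\in C_c^\infty(B_2)$ is a cut-off function for $B_1$. Integration by parts gives
$\int_{B_1\cap\{|z_n|<k\}}|Dz_n|^2\le Ck$. Therefore
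\[
\eps<|\{|Du_n|>N\}\cap B_1|\le|\{|Dz_n|>1\}\cap B_1|\le Ck+k^{-1}\|z_n\|_{L^1}.
\]
Letting $n\to\infty$ and then $k\to0$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{master}]
Fix $s$ with $\max\{1,q_*\}<s<\min\{q,d\}$. Put $\phi:=|\nabla u|$, a continuous function on
$\widehat M$, and $\mathcal F:=\MM_sf+\NN$. Let $\eps>0$, to be chosen at the end, and let $\delta$ be
given by Lemma \ref{approx}. We shall find $\eps_0,\delta_1,C_\eps>0$, and constants $N_1,C$ independent
of $\eps$, such that
\begin{equation}\label{level}
\vol\{\phi>N_1t\}\le\frac{C\eps}t\int_{\{\phi>t/2\}}\phi+\vol\{\mathcal F>\delta_1t^\gamma\}
\qquad\text{for }t>t_0:=C_\eps\|\phi\|_{L^1}.
\end{equation}

Fix $r_1$ with $10r_1\le\min\{r_0,\delta/\Lambda\}$. Choose $C_\eps$ so that the average of $\phi$ on
any ball with radius in $[r_1,80r_1]$ is at most $t_0$. Let $t>t_0$, and let $x$ satisfy $\phi(x)>t$ and
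$\mathcal F(x)\le\delta_1t^\gamma$. There is $r_x\le r_1$ such that
\begin{equation}\label{stop}
\fint_{\BB(x,r_x)}\phi>t\ge\fint_{\BB(x,r)}\phi\qquad\text{for }2r_x\le r\le80r_1 .
\end{equation}
Put $R:=10r_x$ and $T:=C_1t$, and define on $B_4$
\[
\tilde u:=\frac{u\circ\chi_{x,R}}{RT},\qquad\tilde f:=\frac{f\circ\chi_{x,R}}{T^\gamma},\qquad
\kappa:=RT^{\gamma-1}.
\]
Then $-\Delta\tilde u+\kappa|\nabla\tilde u|^\gamma=\kappa\tilde f$ for the $\delta$-flat metric
$R^{-2}\chi_{x,R}^*g$. By \eqref{chart} and \eqref{stop}, we can fix $C_1\ge1$, depending only on the
geometry, so that $\|D\tilde u\|_{L^1(B_4)}\le1$. If $\delta_1$ is small, then
$\|\tilde f\|_{L^s(B_4)}\le C\delta_1\le\delta$. Moreover,
\[
\kappa^{\gamma'}\|\tilde f^-\|_{L^p(B_4)}\le C_2\,(8R)^{\gamma'-\frac dp}\|f^-\|_{L^p(\BB(x,8R))}.
\]
We set $\eps_0:=\delta/C_2$ and require $\delta_1\le(\delta/8)^{\gamma'}$. If $\kappa<1/\delta$, then
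$(8R)^{-\gamma'}>(\delta/8)^{\gamma'}T^\gamma\ge\NN(x)$. By the definition of $\NN$, the right side of
the last display is then at most $\delta$.

Lemma \ref{approx} therefore applies. With $N_1:=2NC_1$, it gives
\[
\vol\big(\{\phi>N_1t\}\cap\BB(x,5r_x)\big)\le C\eps\vol\BB(x,r_x)
\le\frac{2C\eps}t\int_{\BB(x,r_x)\cap\{\phi>t/2\}}\phi ,
\]
where the last step uses the first inequality in \eqref{stop}. By Vitali's lemma, there are disjoint
balls $\BB(x_i,r_{x_i})$ whose fivefold enlargements cover
$\{\phi>N_1t,\ \mathcal F\le\delta_1t^\gamma\}$. Summing over $i$, we obtain \eqref{level}.

Let $m:=q\gamma>1$. We multiply \eqref{level} by $t^{m-1}$ and integrate over $t>t_0$, which gives
\[
N_1^{-m}\int\phi^m\le C\eps\int\phi^m+C\delta_1^{-q}\int\mathcal F^q+t_0^m\vol(\widehat M).
\]
Since $\phi$ is bounded, we can fix $\eps$ small and absorb the first term on the right. For the weak
norm, multiply \eqref{level} by $t^m$, take the supremum and use
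$t^{m-1}\int_{\{\phi>t/2\}}\phi\le C\|\phi\|_{L^{m,\infty}}^m$. In both cases
\[
\|\phi^\gamma\|_X\le C\big(\|\MM_sf\|_X+\|\NN\|_X+t_0^\gamma\big).
\]
Finally, $\|\MM_sf\|_X\le C\|f\|_X$ because $s<q$. Integrating the equation over $\widehat M$, we also
get $t_0^\gamma\le C\int\phi^\gamma=C\int f\le C\|f\|_X$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
The metric is now Euclidean, and letters such as $h,L,R,T$ take new meanings. We write
\[
\HH[u]:=-\Delta u+|Du|^\gamma,\qquad u^\rho(x):=\rho^{\gamma'-2}u(\rho x),
\]
so that $\HH[u^\rho](x)=\rho^{\gamma'}\HH[u](\rho x)$ and
$|Du^\rho|^\gamma(x)=\rho^{\gamma'}|Du|^\gamma(\rho x)$. After a translation and a dilation, we may
assume $\overline{B_1}\subset\Omega$. If \eqref{A} fails, then $q=p=q_c$, or $p<q_c$, or $q\le q_*$. In
each case $q_c>1$, that is, $d>\gamma'$. Constants $c,C$ depend only on $d,\gamma,q$ and $\Omega$,
unless indicated otherwise.

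\subsubsection{Part I: the conditions on $p$}
The building block is a variant of the radial example in \cite{CG}.

\begin{lemma}\label{bubble}
For $h\ge32$ and $0<\eta_0<1$ there is a smooth radial function $b\le0$, supported in
$\overline{B_{h/2}}$, such that:
\begin{enumerate}
\item[(a)] $0\le\HH[b]\le Ch^{-d}$ outside $B_{\eta_0}$, and $|\HH[b]|\le C\eta_0^{-\gamma'}$ in
$B_{\eta_0}$;
\item[(b)] $|Db|\le C\min\{|x|^{-\beta},|x|^{1-d}\}$, and $|Db|\ge c|x|^{-\beta}$ for
$\eta_0\le|x|\le2$;
\item[(c)] $\eta_0^\beta\|b\|_{L^\infty}\to0$ as $\eta_0\to0$, for fixed $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With
$\mu:=(d-1)(\gamma-1)>1$, set
\[
y(r):=\Big(1+(\gamma-1)\int_r^\infty\chi\big(\tfrac{8t}h\big)t^{-\mu}\,dt\Big)^{-\beta},\qquad
b'(r):=r^{1-d}y(r)\,\chi\big(\tfrac{4r}h\big)\Big(1-\chi\big(\tfrac{2r}{\eta_0}\big)\Big),
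\]
and $b(h/2):=0$. Then $y\le1$, and $y$ is comparable to $r^{d-1-\beta}$ for $r\le2$. This gives (b). We
have $y'=\chi(8r/h)r^{-\mu}y^\gamma$ and $\HH[b]=-r^{1-d}(r^{d-1}b')'+(b')^\gamma$. Hence
\[
\HH[b]=\big(1-\chi(\tfrac{8r}h)\big)(b')^\gamma\ \text{ for }\eta_0\le r\le\tfrac h4,\qquad
\HH[b]=-\tfrac4h\,r^{1-d}\chi'(\tfrac{4r}h)+(b')^\gamma\ \text{ for }r\ge\tfrac h4 .
\]
Since $(d-1)\gamma>d$, the first part of (a) follows. For $r\le\eta_0$ we have
$|b''|\le C\eta_0^{-\gamma'}$, which gives the second part. Finally, (c) follows from
$\|b\|_{L^\infty}\le C\int_{\eta_0/2}^hr^{-\beta}dr$.
\end{proof}

\emph{The case $q=p=q_c$.} This case is already in \cite{CG}. Take $h=32$ and $u=b^h$. As
$\eta_0\to0$, the norm $\|\HH[u]\|_{L^{q_c}}$ stays bounded, while
$\int|Du|^{\gamma q_c}\ge c\log(1/\eta_0)$.

\smallskip
In the remaining cases $1<q<q_c$. For $J\in\mathbb N$ we set
\[
Z:=h\{0,\dots,2^J-1\}^d,\qquad n:=2^{Jd},\qquad R:=\sqrt d\,h2^J,\qquad S:=\sum_{z\in Z}b(\cdot-z).
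\]
The summands live in disjoint open balls contained in $B_R$. By Lemma \ref{bubble},
\begin{equation}\label{lattice}
\int|\HH[S]|^q\le Cn\big(h^{d-qd}+\eta_0^{d-q\gamma'}\big),\qquad cn\le\int|DS|^{q\gamma}\le Cn .
\end{equation}
Given $\theta\in(0,1)$, we define $\rho$ by
\begin{equation}\label{rho}
\rho^{\frac dq-\gamma'}=\theta n^{\frac1q},\qquad\text{that is,}\qquad
\rho=c(\theta,h)\,R^{\frac d{d-q\gamma'}} .
\end{equation}
The rescaling $u\mapsto u^\rho$ divides the $L^q$ norms of $\HH[u]$ and $|Du|^\gamma$ by
$\theta n^{1/q}$. Note that $\rho/R\to\infty$ as $J\to\infty$.

\smallskip
\emph{The case $p<q_c$.} Choose $h$ with $h^{d-qd}\le\theta^{2q}$, and then $J$ with $\rho>R$. The
function $u=S^\rho$ is supported in $B_1$. For small $\eta_0$, \eqref{lattice} gives
$\|\HH[u]\|_{L^q}\le C\theta$ and $\||Du|^\gamma\|_{L^q}\ge c/\theta$. Moreover
$\int(\HH[u]^-)^p\le C(\rho,n,p)\,\eta_0^{d-p\gamma'}$, which is less than $1$ for small $\eta_0$. We
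conclude by letting $\theta\to0$.

\subsubsection{Part II: the condition on $q$}
Assume from now on that $1<q\le q_*$. Then $d\ge6$ and
\[
\tau:=d-1-q\gamma\gamma'\ge0 .
\]
We must get rid of the negative part of $\HH[S]$, which lies in the balls $B_{\eta_0}(z)$. To this end
we build a supersolution and an inexpensive obstacle below it, and place a solution between the two.

We say that a continuous function $\psi$ is a \emph{$\lambda$-supersolution} if every point $x$ has a
neighbourhood on which some $w\in C^2$ satisfies $w\ge\psi$, $w(x)=\psi(x)$ and $\HH[w](x)\ge-\lambda$.

\begin{prop}\label{tree}
For every $\theta\in(0,1)$ there are $h$ and $\eta_0$ such that, for all large $J$, one can find
$\underline u\in C^\infty(\R^d)$ and a $0$-supersolution $\psi\ge\underline u$ with the following
properties:
\begin{enumerate}
\item[(i)] $\underline u=\psi=\alpha|x|^{2-d}$ outside $B_{10R}$, where $0<\alpha\le CR^{d-1}$;
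\item[(ii)] $\|\HH[\underline u]\|_{L^q(\R^d)}\le\theta^2n^{1/q}$;
\item[(iii)] $\underline u=\psi$ on an open set $E\subset B_R$ with
$\int_E|D\underline u|^{q\gamma}\ge cn$.
\end{enumerate}
\end{prop}

The next lemma is an estimate of Lewy--Stampacchia type, proved by the usual penalization.

\begin{lemma}\label{obstacle}
Let $\lambda>0$ and $\underline u\in C_c^\infty(\Omega)$, and let $\psi\in C_c(\Omega)$ be a
$\lambda$-supersolution with $\psi\ge\underline u$. Then there are $u_k\in C^2(\overline\Omega)$ with
$\partial_\nu u_k=0$ and $-2\lambda\le\HH[u_k]\le\HH[\underline u]^+$, which converge in
$C^1(\overline\Omega)$ to a function lying between $\underline u$ and $\psi$.
\end{lemma}

\begin{proof}
Let $F:=\HH[\underline u]^+$ and $\Theta(t):=\min\{t^+,1\}$. For $\mu>0$ consider the problem
\begin{equation}\label{pen}
\mu(u-\underline u)+\HH[u]=F-(F+\lambda)\,\Theta\Big(\frac{u-\underline u}\mu\Big),\qquad
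\partial_\nu u=0 .
\end{equation}
If a $C^2$ function with zero normal derivative has a local extremum at a boundary point, then its
gradient vanishes there and its Hessian is semidefinite. So boundary extrema can be treated like
interior ones.

Equation \eqref{pen} has the form $\mu u-\Delta u=G(x,u)-|Du|^\gamma$, with $G$ bounded and Lipschitz.
Let $t\in(0,1]$, and let $u\in C^2(\overline\Omega)$ solve $\mu u-\Delta u=t(G(x,u)-|Du|^\gamma)$ with
$\partial_\nu u=0$. Then $\mu|u|\le\|G\|_\infty$ and $\HH[t^\beta u]=t^\beta(tG-\mu u)$. Theorem
\ref{main1} with both exponents equal to $2d$, together with \eqref{cz}, bounds $u$ in $W^{2,2d}$
uniformly in $t$. By the Leray--Schauder theorem in $C^1(\overline\Omega)$ and linear regularity theory,
\eqref{pen} has a solution $u\in C^2(\overline\Omega)$.

At a negative minimum of $u-\underline u$ we would have $\HH[u]\le\HH[\underline u]\le F$, contradicting
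\eqref{pen}. At a maximum of $u-\psi$ larger than $\mu$, comparison with the function $w$ would give
$\HH[u]\ge-\lambda$, whereas \eqref{pen} gives $\HH[u]<-\lambda$. Hence
$\underline u\le u\le\psi+\mu$. For small $\mu$, \eqref{pen} now yields $-2\lambda\le\HH[u]\le F$. By
Theorem \ref{main1} these solutions are bounded in $W^{2,2d}$, and so they converge in $C^1$ along a
sequence $\mu\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3} for $q\le q_*$]
Take $\underline u,\psi$ from Proposition \ref{tree} and $\rho$ from \eqref{rho}. For large $J$ and
$|x|\ge\frac14$ we have $\underline u^\rho=\psi^\rho=\rho^{\gamma'-d}\alpha|x|^{2-d}$. By \eqref{rho},
$\rho^{d-\gamma'}\ge c(\theta,h)R^d$, so the coefficient $\rho^{\gamma'-d}\alpha$ tends to $0$ as
$J\to\infty$. Let $\zeta\in C_c^\infty(B_1)$ be non-negative and equal to $1$ on $B_{1/2}$. For large
$J$, the function $\zeta\psi^\rho$ is a $\theta$-supersolution and
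$\|\HH[\zeta\underline u^\rho]\|_{L^q(\Omega)}\le C\theta$.

We apply Lemma \ref{obstacle} to $\zeta\underline u^\rho$ and $\zeta\psi^\rho$. The limit function
equals $\underline u^\rho$ on the open set $\rho^{-1}E$. Hence, for large $k$,
\[
\|\HH[u_k]^+\|_{L^q}\le C\theta,\qquad\|\HH[u_k]^-\|_{L^\infty}\le2\theta,\qquad
\||Du_k|^\gamma\|_{L^q}\ge c/\theta .
\]
As $\theta$ is arbitrary, the theorem follows.
\end{proof}

It remains to prove Proposition \ref{tree}. The cross-section of the channels is a truncated version of
the barriers used for state-constraint problems in \cite{LL}.

\begin{lemma}\label{barrier}
Let $R_0:=d\gamma'+1$. For every $K\ge1$ there is a radial function $\Phi\in C^2(\R^d)$, $\Phi\ge0$,
with $\Phi\le1$ in $B_1$ and $\Phi\ge K$ outside $B_{R_0}$, such that
$\Phi_\eta(x):=\eta^{1-\beta}\Phi(x/\eta)$ satisfies, for all $\eta>0$,
\[
\Delta\Phi_\eta\le\max\{\eta^{-\beta},|D\Phi_\eta|\}^\gamma\ \text{ in }\R^d,\qquad
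|\partial_\eta\Phi_\eta|\le(2+\beta)R_0|D\Phi_\eta|\ \text{ in }B_{R_0\eta}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(0)=0$ and $\Phi'=v$, where $v(0)=0$ and $v'=\frac1d\min\{\max\{1,v\},K\}^\gamma$. Then $v=r/d$
for $r\le d$, and $v$ reaches $K$ before $r=d+d\beta=R_0-1$. This gives the pointwise bounds for $\Phi$.
As $v$ is convex, $v/r\le v'$, and so $\Delta\Phi\le dv'\le\max\{1,v\}^\gamma$. The first inequality
follows by scaling. For the second, note that with $\xi=x/\eta$,
\[
\partial_\eta\Phi_\eta(x)=\eta^{-\beta}\big((1-\beta)\Phi(\xi)-\xi\cdot D\Phi(\xi)\big),\qquad
0\le\Phi(\xi)\le|\xi||D\Phi(\xi)|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
We use two further parameters, $j_0\in\mathbb N$ and $A\ge1$. The parameters will be fixed in the order
$h,j_0,A,\eta_0,J$, with $\eta_0\le1/A$ and $J>j_0\ge1$.

\emph{Step 1: the tree.} For $z\in Z$ and $0\le j\le J$, let $z^{(j)}$ be obtained by rounding the
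coordinates of $z$ down to multiples of $h2^j$. Thus $z^{(0)}=z$ and $z^{(J)}=0$. Put
$z^{(J+1)}:=8Re_1$, and define the times
\[
t_j:=\sqrt d\,h(2^j-1)\quad(0\le j\le J),\qquad t_{J+1}:=t_J+8R .
\]
Let $\sigma_z:[0,t_{J+1}]\to\R^d$ be the piecewise affine path with $\sigma_z(t_j)=z^{(j)}$. Its speed
is at most $1$. On $[t_j,t_{j+1}]$ it is determined by $z^{(j)}$, and it stays within distance $Ch2^j$
of that point. There are $n2^{-jd}$ different points $z^{(j)}$, and they are $h2^j$-separated.

\emph{Step 2: width and depth.} Let $T:=t_{j_0}$ and $C_0:=1+(2+\beta)R_0$, and set
\[
\eta(t):=\begin{cases}\eta_0e^{-At},&t\le T,\\ \eta(T)(t/T)^{1/(2\gamma')},&t\ge T,\end{cases}
\qquad L(t):=\frac{\eta_0^{-\beta}}A+C_0\int_0^t\eta^{-\beta}.
\]
Then $|\eta'|\le1$ and $\eta(t)\le\eta_0\max\{1,t^{1/2}\}$. Since $\frac\beta{2\gamma'}<\frac12$,
integration gives
\begin{equation}\label{depth}
L(t)\le CA^{-1}\eta(t)^{-\beta}\ \text{ for }t\le T,\qquad
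L(t)\le Ct\,\eta(t)^{-\beta}\ \text{ for }t\ge T .
\end{equation}
Let $H:=2L(t_{J+1})$. As $J\to\infty$, we have $\eta(t_{J+1})/R\to0$ and
$H/R\le C\eta(t_{J+1})^{-\beta}\to0$. We take $J$ so large that $H\le R$ and $2R_0\eta(t)<R$ on
$[0,t_{J+1}]$.

\emph{Step 3: the supersolution.} Let $\Pi$ be the Newtonian potential of a smooth, radial, non-negative
function supported in $B_2\setminus B_1$, normalized so that $\Pi=1$ on $B_1$. Then $\Pi$ is
superharmonic, $\Pi\le1$, $\Pi$ is a multiple of $|x|^{2-d}$ outside $B_2$, and $\Pi\le\frac12$ outside
$B_7$. Set
\[
P(x):=H\,\Pi(x/R),\qquad u_0:=P+S\le H .
\]
Since $P$ is constant on $B_R$, we have $\HH[u_0]=\HH[P]+\HH[S]$. This is non-negative outside the balls
$B_{\eta_0}(z)$. Take $K$ in Lemma \ref{barrier} so large that $K\eta^{1-\beta}>L$ on $[0,t_{J+1}]$, and
define
\[
\psi_{z,t}(x):=H-L(t)+\Phi_{\eta(t)}(x-\sigma_z(t)),\qquad
\psi:=\min\Big\{u_0,\ \min_{z\in Z,\ 0\le t\le t_{J+1}}\psi_{z,t}\Big\}.
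\]
By the choice of $K$,
\begin{equation}\label{outside}
\psi_{z,t}>H\ge u_0\quad\text{outside }B_{R_0\eta(t)}(\sigma_z(t)).
\end{equation}
We claim that $\psi$ is a $0$-supersolution, provided that
\begin{equation}\label{eta0}
\eta_0+\eta_0^\beta\|b\|_{L^\infty}<1/A .
\end{equation}
By Lemma \ref{bubble}(c), this holds for small $\eta_0$.

Suppose first that $\psi(x)=u_0(x)$. In $B_{\eta_0}(z)$, \eqref{eta0} gives
$\psi_{z,0}\le H-L(0)+\eta_0^{1-\beta}<H-\|b\|_{L^\infty}\le u_0$. So $x$ is in none of these balls, and
we take $w=u_0$.

Otherwise $\psi(x)=\psi_{z,t}(x)<u_0(x)$ for some $z$ and $t$, and $|x-\sigma_z(t)|<R_0\eta(t)$ by
\eqref{outside}. We cannot have $t=t_{J+1}$, since then $|x|\ge7$R and
$u_0(x)\le H/2\le\psi_{z,t}(x)$. By minimality, the right derivative of $\psi_{z,t}(x)$ with respect to
$t$ is non-negative. Using $|\sigma_z'|\le1$, $|\eta'|\le1$ and Lemma \ref{barrier}, we get
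\[
0\le-C_0\,\eta(t)^{-\beta}+C_0\,|D\Phi_{\eta(t)}(x-\sigma_z(t))| .
\]
Thus $|D\psi_{z,t}(x)|\ge\eta(t)^{-\beta}$, and Lemma \ref{barrier} gives $\HH[\psi_{z,t}](x)\ge0$. We
take $w=\psi_{z,t}$, and the claim is proved.

\emph{Step 4: the obstacle.} For $j<j_0$, divide $[t_j,t_{j+1}]$ into intervals with length between
$\frac1{2A}$ and $\frac1A$. For $j\ge j_0$, leave it undivided; on it, both $t$ and the length of the
interval are comparable to $h2^j$. On each resulting interval $I$, the function $\eta$ is comparable to
$\eta_I:=\max_I\eta$. By \eqref{depth},
\[
\eta_I\le C|I|,\qquad L_I:=\max_IL\le C|I|\,\eta_I^{-\beta}.
\]
Let $I\subset[t_j,t_{j+1}]$. For each of the $n2^{-jd}$ values of $z^{(j)}$, take a smooth non-negative
function that equals $L_I$ within distance $R_0\eta_I$ of the segment $\sigma_z(I)$, vanishes beyond
distance $2R_0\eta_I$, and has $k$-th derivatives bounded by $CL_I\eta_I^{-k}$ for $k=1,2$. Let $\phi_I$
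be the sum of these functions. By Step 1 their supports have bounded overlap. Hence
\[
|\supp\phi_I|\le Cn2^{-jd}|I|\eta_I^{d-1},\qquad
|D\phi_I|^\gamma+|\Delta\phi_I|\le C|I|^\gamma\eta_I^{-\gamma\gamma'},
\]
where we used $|I|/\eta_I\le C(|I|/\eta_I)^\gamma$ for the Laplacian. Since $\tau\ge0$, it follows that
\begin{equation}\label{cost}
\int\big(|D\phi_I|^{q\gamma}+|\Delta\phi_I|^q\big)\le Cn2^{-jd}|I|^{1+q\gamma}\eta_I^{\tau}
\le\begin{cases}CnA^{-1-q\gamma},&j<j_0,\\ Cn\,h^{d-q\gamma'}2^{-jq\gamma'},&j\ge j_0 .\end{cases}
\end{equation}
Set $\phi:=\sum_I\phi_I$ and $\underline u:=u_0-\phi$. On $B_{R_0\eta(t)}(\sigma_z(t))$ we have
$\underline u\le H-L(t)\le\psi_{z,t}$. Together with \eqref{outside}, this shows that
$\underline u\le\psi\le u_0$. In particular, the three functions agree outside $\supp\phi$. As
$\supp\phi\subset B_{10R}$ and $H\le R$, property (i) holds.

\emph{Step 5: choice of the parameters.} There are at most $2AT$ intervals with $j<j_0$. By
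\eqref{cost} and Minkowski's inequality,
\begin{equation}\label{phi}
\frac{\|D\phi\|_{L^{q\gamma}}}{n^{1/(q\gamma)}}+\frac{\|\Delta\phi\|_{L^q}}{n^{1/q}}
\le CTA^{-\frac1{q\gamma}}+C(h)\,2^{-j_0\beta}.
\end{equation}
The bound $\eta_I\le C\eta_0(h2^j)^{1/2}$ gives
\begin{equation}\label{supp}
|\supp\phi|\le Cn\,\eta_0^{d-1}\sum_{j\ge0}2^{-jd}(h2^j)^{\frac{d+1}2}\le C(h)\,\eta_0^{d-1}n .
\end{equation}
Since $(d-1)q\gamma>d$ and $H/R\to0$, we have
\begin{equation}\label{plateau}
\int\big(|DP|^{q\gamma}+|\Delta P|^q\big)\le CR^d\big((H/R)^{q\gamma}+(H/R^2)^q\big)=o(n)
\quad\text{as }J\to\infty .
\end{equation}
In particular $\|Du_0\|_{L^{q\gamma}}^{q\gamma}\le Cn$ for large $J$, by \eqref{lattice}. H\"older's
inequality yields
\[
\|\HH[\underline u]\|_{L^q}\le\|\HH[S]\|_{L^q}+\|\HH[P]\|_{L^q}+\|\Delta\phi\|_{L^q}
+C\|D\phi\|_{L^{q\gamma}}\big(\|Du_0\|_{L^{q\gamma}}+\|D\phi\|_{L^{q\gamma}}\big)^{\gamma-1}.
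\]
We take $h$ large in \eqref{lattice}, then $j_0$ and $A$ large in \eqref{phi}. Next we take $\eta_0$
small in \eqref{lattice} and \eqref{eta0}, and finally $J$ large in \eqref{plateau}. This gives (ii).

For (iii), let $E:=\bigcup_{z\in Z}\{1<|x-z|<2\}\setminus\supp\phi$. By \eqref{supp}, we can also
require $\eta_0$ to be so small that $|E|\ge\frac n2|B_2\setminus B_1|$. On $E$ we have
$\underline u=\psi=u_0$, and $|Du_0|\ge c$ by Lemma \ref{bubble}(b).
\end{proof}

\subsection{Final remarks}

\begin{rem}[Strong solutions]
Let $p<\infty$ in Theorem \ref{main1}, and let $u\in W^{2,p}(\Omega)$ solve \eqref{hj}. The Neumann heat
semigroup approximates $u$ in $W^{2,p}\subset W^{1,p\gamma}$ by smooth functions satisfying the boundary
condition, and the corresponding sources converge in $L^p$. So the estimate holds for such $u$. In the
same way, Theorem \ref{main2} holds for $u\in W^{2,q_c}(\Omega)$, after halving $\eps_*$. It therefore
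contains \cite[Theorem 1.1]{Ko}.
\end{rem}

\begin{rem}[The constants]
Our constants are independent of $f$ and $u$. They are not explicit, because Lemma \ref{approx} is
proved by compactness. They depend on the geometry through the charts \eqref{chart}, the volume and the
linear estimates \eqref{cz}. In the convex setting of \cite{GP}, the bound for $\Delta u$ and
$|\nabla u|^\gamma$ involves only the volume, a Sobolev constant and a lower bound for the Ricci
curvature. We do not recover that dependence.
\end{rem}

\section{Applications}\label{s4}

Since the estimate of Theorem \ref{main1} is linear in the source, it does not deteriorate as the
viscosity vanishes.

\begin{cor}
Let $q$, $p$ and $C$ be as in Theorem \ref{main1}, and let $\eps>0$. If $u\in C^2(\overline\Omega)$
solves $-\eps\Delta u+|\nabla u|^\gamma=f$ with $\partial_\nu u=0$, then
\[
\eps\|D^2u\|_{L^q(\Omega)}+\||\nabla u|^\gamma\|_{L^q(\Omega)}
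\le C\big(\|f^+\|_{L^q(\Omega)}+\|f^-\|_{L^p(\Omega)}\big).
\]
\end{cor}

\begin{proof}
The function $\eps^{-\beta}u$ solves \eqref{hj} with source $\eps^{-\gamma'}f$.
\end{proof}

Linearity also allows us to absorb lower-order terms. This extends the gradient estimate
\cite[Theorem 3.1]{GP} to non-convex domains and to all $q>\max\{1,q_c\}$. It also gives maximal
regularity in the presence of a drift, which was excluded in \cite[Theorem 3.2]{GP}.

\begin{cor}
Let $d<m<\infty$ and $\max\{1,q_c\}<q\le m$. Let $B$ be a continuous vector field on $\overline\Omega$
with $\|B\|_{L^m(\Omega)}\le\theta$. If $u\in C^2(\overline\Omega)$ solves
$-\Delta u+|\nabla u|^\gamma+g(B,\nabla u)=f$ with $\partial_\nu u=0$, then
\[
\|D^2u\|_{L^q(\Omega)}+\||\nabla u|^\gamma\|_{L^q(\Omega)}\le C\big(1+\|f\|_{L^q(\Omega)}\big),
\]
where $C$ depends only on $(\overline\Omega,g),\gamma,q,m,\theta$. In particular, if $q<d$, then
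$\|\nabla u\|_{L^{qd/(d-q)}(\Omega)}\le C(1+\|f\|_{L^q(\Omega)})$.
\end{cor}

\begin{proof}
Let $\frac1r=\frac1q-\frac1m$. By Theorem \ref{main1} with $p=q$, the left side is at most
$C\|f\|_{L^q}+C\theta\|\nabla u\|_{L^r}$. As $m>d$, the embedding $W^{1,q}\subset L^r$ is compact. By
Ehrling's lemma and Young's inequality, for every $\eps>0$,
\[
\|\nabla u\|_{L^r}\le\eps\|D^2u\|_{L^q}+C_\eps\|\nabla u\|_{L^q}
\le\eps\big(\|D^2u\|_{L^q}+\||\nabla u|^\gamma\|_{L^q}\big)+C'_\eps .
\]
We conclude by taking $\eps$ small. The last assertion follows from the Sobolev inequality.
\end{proof}

\begin{rem}[Mean Field Games]
In a stationary Mean Field Game with coupling $m^\alpha$, the source is $f=m^\alpha-\lambda\ge-|\lambda|$,
where $m$ is the density and $\lambda$ is the ergodic constant. For classical solutions, Theorem
\ref{main1} gives
\[
\|D^2u\|_{L^q(\Omega)}+\||\nabla u|^\gamma\|_{L^q(\Omega)}\le C\big(\|m^\alpha\|_{L^q(\Omega)}+|\lambda|\big)
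\qquad\text{for all }q>\max\{1,q_*\}.
\]
This does not by itself enlarge the range of $\alpha$ for which \cite{GP} obtains smooth solutions.
That argument needs the drift $|\nabla u|^{\gamma-1}$ in $L^r$ for some $r>d$, which corresponds to
$q>q_c$.
\end{rem}

\end{document}
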